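# Exact dimensionality of hyperbolic stationary measures for arbitrary driving laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ergodic hyperbolic stationary measure of a random composition of $C^{1+\beta}$ maps of a closed manifold is exact dimensional, assuming only logarithmic moment conditions. The driving law need not be discrete or have finite entropy, and the maps need not be invertible. For diffeomorphisms we prove a Ledrappier–Young formula, and when there are zero exponents we prove two-sided dimension bounds. This extends theorems of Brown–Lee, Brown–Rodriguez Hertz and Ledrappier–Lessa.

## 1. Introduction

Let $M\subset\mathbb R^N$ be a closed smooth manifold of dimension $d$, with the induced metric. Let $\nu$ be a probability measure on self-maps of $M$. A probability measure $\mu$ on $M$ is *stationary* if $\int f_*\mu\,d\nu(f)=\mu$. It is *hyperbolic* if no Lyapunov exponent vanishes. It is *exact dimensional* if $\log\mu(B(x,r))/\log r$ converges $\mu$-almost everywhere to a constant as $r\to0$.

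### 1.1. Previous results

For a single diffeomorphism, exact dimensionality of hyperbolic measures is due to Young [Y] on surfaces and to Barreira, Pesin and Schmeling [BPS] in general, building on Ledrappier and Young [LY]. Bounds that allow zero exponents are in [LY] and [BOR]. Shu [S] treated local diffeomorphisms, and Liu and Xie [LX] treated sample measures of random diffeomorphisms.

For stationary measures, the best known results are the following.

* Brown and Lee [BL, Theorem 1.2] assume that $\nu$ is a **discrete measure of finite entropy** on $\mathrm{Diff}^{1+\beta}(M)$ with $\log\|f^{\pm1}\|_{C^{1+\beta}}\in L^1(\nu)$. They prove that every ergodic hyperbolic stationary measure is exact dimensional, with dimension the sum of a stable and an unstable dimension.
* Under the same hypotheses, Brown and Rodriguez Hertz [BRH] prove exact dimensionality along stable manifolds and a Ledrappier–Young formula for Furstenberg entropy. They leave open whether discreteness and finite entropy are needed [BRH, §2.5].
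* Mukherjee [Mu] allows arbitrary laws on $C^1$ diffeomorphisms with a logarithmic moment, when **all exponents are equal and negative**. He records the case of non-discrete laws with several negative exponents as open.
* Furstenberg measures on flag manifolds are exact dimensional for **discrete** laws, by Ledrappier and Lessa [LL], following [HS] and [R]. For general laws, [LL] proves the lower bound. Feng [F] treats finite affine systems.

### 1.2. New results

Write $m_\lambda$ for the multiplicity of the exponent $\lambda$, with $m_0=0$ in the hyperbolic case. Let $h$ be the usual fibre entropy of the random system. Let $h^F=\int D_{\rm KL}(f_*\mu\,\|\,\mu)\,d\nu(f)$ be the Furstenberg entropy.

**Theorem A.** *Let $0<\beta\le1$, let $\nu$ be any Borel probability measure on $C^1(M,M)$, and let $\mu$ be an ergodic stationary measure. Assume*
$$\int\log^+\|f\|_{C^{1+\beta}}\,d\nu<\infty,\qquad \iint\log^+\|(D_xf)^{-1}\|\,d\mu\,d\nu<\infty.\tag{1.1}$$
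*Let $\gamma_\lambda\in[0,m_\lambda]$, for $\lambda\ne0$, be the partial dimensions given by Theorem B(a) below. Put $\delta^s=\sum_{\lambda<0}\gamma_\lambda$ and $\delta^u=\sum_{\lambda>0}\gamma_\lambda$. Then for $\mu$-almost every $x$,*
$$\delta^s+\delta^u\le\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\le\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\le\delta^s+\delta^u+m_0 .$$
*In particular, if $\mu$ is hyperbolic, it is exact dimensional of dimension $\delta^s+\delta^u$. If $\nu$ is carried by diffeomorphisms, then, whether or not $\mu$ is hyperbolic,*
$$\sum_{\lambda<0}\gamma_\lambda|\lambda|=h+h^F,\qquad\sum_{\lambda>0}\gamma_\lambda\lambda=h.\tag{1.2}$$

In the setting of [BL], $\delta^s$ and $\delta^u$ are the stable and unstable dimensions used there (see §8). So Theorem A contains their theorem and extends it in three ways.

1. Discreteness and finite entropy are removed. This answers the question of [BRH] for exact dimensionality and the entropy formula. It is new even when all exponents are negative.
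2. The maps may be non-invertible and may have critical points.
3. Zero exponents are allowed, with an error of at most $m_0$.

For example, for any law on surface diffeomorphisms satisfying (1.1), with exponents $\lambda^s<0<\lambda^u$, we get $\dim\mu=h/\lambda^u+(h+h^F)/|\lambda^s|$.

The second condition in (1.1) cannot simply be dropped, since every measure is stationary for a suitable law on constant maps. With a zero exponent, exact dimensionality can fail for a single map [LM]. We do not treat maps that are only $C^1$.

**Corollary.** *(i) Let $\nu$ be any probability measure on $SL_n(\mathbb R)$ with $\int\log\|g\|\,d\nu<\infty$ and simple Lyapunov spectrum. Every ergodic stationary measure on every full or partial flag manifold is exact dimensional.*

*(ii) Let $\nu$ be any law on invertible affine maps $x\mapsto Ax+b$ of $\mathbb R^d$, with $\log^+\|A^{\pm1}\|$ and $\log^+|b|$ integrable and with negative top exponent. Its stationary measure is exact dimensional.*

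### 1.3. The general theorem

Let $(a_k,q_k,x_k)_{k\in\mathbb Z}$ be an ergodic stationary process. Here $a_k$ lies in a standard Borel space, $q_k$ lies in a countable set with $H(q_0)<\infty$, and $x_k\in M$. Let $(a,q,y)\mapsto f_{a,q}(y)\in M$ be Borel, put $f_k=f_{a_k,q_k}$, and suppose that $x_{k+1}=f_k(x_k)$. We work on the space $\Omega$ of all sequences satisfying this relation, with the law $\mathbb P$ and the shift $T$.

A positive random variable $K$ is *tempered* if $k^{-1}\log K\circ T^k\to0$ almost surely as $k\to\pm\infty$. We assume the following.

* **(H1)** Almost surely $f_k$ has an invertible derivative $A_k$ at $x_k$, and $\log^+\|A_0^{\pm1}\|\in L^1$.
* **(H2)** For some $\beta\in(0,1]$ and some tempered $K\ge1$, we have $|f_0(\exp_{x_0}v)-x_1-A_0v|\le K|v|^{1+\beta}$ whenever $|v|\le1/K$.

For $t\ge0$, let $Q_t(x)$ be the cube containing $x$ with side in $(e^{-t}/2,e^{-t}]$, in a generic translate of the dyadic grid of $\mathbb R^N$ (fixed in §2). Put $\mathcal A_k=\sigma(a_j:j\ge k)$ and $\mathcal A_{-\infty}=\sigma(a_j:j\in\mathbb Z)$. For $\alpha>0$, put
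$$\mathcal S^\alpha=\sigma\big(a_k,\,q_k,\,Q_{\alpha k}(x_k):k\ge0\big),\qquad \mathcal U^\alpha=\mathcal A_{-\infty}\vee\sigma\big(q_{-k-1},\,Q_{\alpha k}(x_{-k}):k\ge0\big).$$
These play the role of partitions into local strong stable and strong unstable manifolds.

Let $\underline{\dim}(\mathcal F)$ and $\overline{\dim}(\mathcal F)$ be the lower and upper local dimensions, at $x_0$, of the conditional law of $x_0$ given $\mathcal F$. Write $\dim(\mathcal F)$ when they agree.

**Theorem B.** *Assume (H1) and (H2). There are constants $\gamma_\lambda\in[0,m_\lambda]$, for $\lambda\neq0$, such that the following hold almost surely.*

*(a) If $-\alpha$ is not an exponent, then $\dim(\mathcal S^\alpha)=\sum_{\lambda<-\alpha}\gamma_\lambda$. If $\alpha$ is not an exponent, then $\dim(\mathcal U^\alpha)=\sum_{\lambda>\alpha}\gamma_\lambda$.*

*(b) $\delta^s+\delta^u\le\underline{\dim}(\mathcal A_0)\le\overline{\dim}(\mathcal A_0)\le\delta^s+\delta^u+m_0$.*

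*(c) Suppose that $q_k$ is constant and all the maps are injective. Then (1.2) holds, where $h$ is the entropy of $T$ relative to $\mathcal A_{-\infty}$ and $h^F$ is the conditional mutual information $I(a_{-1};x_0\mid\mathcal A_0)$.*

For constant $q_k$, this removes the finite entropy hypothesis from the theorem on fibre measures of skew products in [BL, §2]. For constant $a_k$, it contains their result on the law of $x_0$.

### 1.4. Method

We reveal the past one step at a time and measure what each step says about the cube $Q_t(x_0)$. After a shift of time, step $l$ concerns the observation $Q_t(x_l)$. If $l\to\infty$ and $-t/l$ stays in a gap of the Lyapunov spectrum, this observation carries asymptotically the information of a fixed tail σ-algebra. Each step therefore contributes a fixed mutual information, which is finite even when the noise has infinite entropy.

Telescoping along the past goes back to Ledrappier [L], and mutual information is used in this subject in [LL]. Lemma 2.1 uses the likelihood-ratio argument of Algoet and Cover [AC]. The generic grid follows the idea of [LS], and Lemma 3.2 is Mañé's construction [Ma]. Section 5 recasts the counting argument of [BPS]. Section 6 follows the outline of [LY, §12], as does [BL].

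## 2. Information estimates

All σ-algebras are taken modulo null sets, and a random variable also denotes the σ-algebra it generates. The *atoms* of an explicitly generated σ-algebra are the level sets of its generators. *Discrete* means countably valued. For discrete $Y$, put
$$J(Y\mid\mathcal F)=-\log\mathbb P(Y=y\mid\mathcal F)\big|_{y=Y},\qquad H(Y\mid\mathcal F)=\mathbb E\,J(Y\mid\mathcal F).$$

Let $\iota(\mathcal X;\mathcal Y\mid\mathcal F)$ be the conditional information density. It is the logarithm, evaluated at the sample, of the density of the joint law with respect to the law that makes $\mathcal X$ and $\mathcal Y$ conditionally independent given $\mathcal F$. Put $I=\mathbb E\,\iota\in[0,\infty]$, with $I=\infty$ if there is no density. We use the following standard facts [P, Chapters 2–3].

* The density $\iota$ is symmetric in $\mathcal X,\mathcal Y$, and is unchanged if $\mathcal F$ is joined to either. It is integrable when $I<\infty$.
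* The chain rule holds: $\iota(\mathcal X;\mathcal Y\vee\mathcal Z\mid\mathcal F)=\iota(\mathcal X;\mathcal Y\mid\mathcal F)+\iota(\mathcal X;\mathcal Z\mid\mathcal F\vee\mathcal Y)$. The left side exists exactly when both terms on the right do. The same rule holds for $I$ in $[0,\infty]$.
* For discrete $Y$, we have $\iota(Y;\mathcal X\mid\mathcal F)=J(Y\mid\mathcal F)-J(Y\mid\mathcal F\vee\mathcal X)$.
* If $\mathcal Y_n\uparrow\mathcal Y$, then $I(\mathcal X;\mathcal Y_n\mid\mathcal F)\uparrow I(\mathcal X;\mathcal Y\mid\mathcal F)$.

For random variables indexed by $t\in\mathbb N$, write $V_t\lesssim W_t$ if $\limsup(V_t-W_t)/t\le0$ almost surely. Write $V_t\approx W_t$ if this holds in both directions.

**Lemma 2.1.** *Let $Y$ and $C$ be discrete. Every object below except $C$ may depend on $t$.*

*(a) If $w(y)\ge0$ are $\mathcal F$-measurable and $\mathbb E\sum_yw(y)\le1$, then $J(Y\mid\mathcal F)\lesssim-\log w(Y)$.*

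*(b) If $\mathcal F\subset\mathcal F'$, then $J(Y\mid\mathcal F')\lesssim J(Y\mid\mathcal F)$.*

*(c) $J(Y\mid\mathcal F)\lesssim\log\#\{y:\mathbb P(Y=y\mid\mathcal F)>0\}$.*

*(d) $J(Y\mid\mathcal F\vee C)\approx J(Y\mid\mathcal F)$.*

*(e) Suppose that $\mathcal E_l\subset\mathcal F_l$ and $\mathcal F_l\vee\mathcal X_l\subset\mathcal F_{l+1}$ for $l$ in a finite range. Then $\sum_l\iota(\mathcal X_l;\mathcal F_l\mid\mathcal E_l)\gtrsim0$, provided these densities exist.*

*(f) $\iota(Y;\mathcal X\mid\mathcal F)\lesssim\iota(\mathcal Z;\mathcal X\mid\mathcal F)+J(Y\mid\mathcal F\vee\mathcal Z)$, provided the density on the right exists.*

*Proof.* By Markov's inequality and Borel–Cantelli, $\mathbb Ee^{V_t}\le1$ implies $V_t\lesssim0$. This gives (a), because $\mathbb E[w(Y)e^{J(Y\mid\mathcal F)}]\le\mathbb E\sum_y w(y)$.

For (b), apply (a) to $\mathcal F'$ with $w(y)=\mathbb P(Y=y\mid\mathcal F)$. For (c), use uniform weights. Part (d) follows from (b), from $J(Y\mid\mathcal F)\le J(Y\mid\mathcal F\vee C)+J(C\mid\mathcal F)$, and from $J(C\mid\mathcal F)\lesssim J(C)\approx0$.

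In (e), the $l$-th term $\iota_l$ is $\mathcal F_{l+1}$-measurable. As a log-likelihood ratio it satisfies $\mathbb E[e^{-\iota_l}\mid\mathcal F_l]\le1$. Hence $\mathbb E\exp(-\sum_l\iota_l)\le1$.

For (f), the chain rule gives
$$\iota(Y;\mathcal X\mid\mathcal F)+\iota(\mathcal Z;\mathcal X\mid\mathcal F\vee Y)=\iota(\mathcal Z;\mathcal X\mid\mathcal F)+\iota(Y;\mathcal X\mid\mathcal F\vee\mathcal Z).$$
The second term is $\gtrsim0$ by (e), and the last is at most $J(Y\mid\mathcal F\vee\mathcal Z)$. ∎

A *filtration* will mean a sequence $\mathcal G_k=T^{-k}\mathcal G_0$ with $\mathcal G_0\subset\mathcal G_{-1}$. We write $\mathcal G_{-\infty}=\bigvee_k\mathcal G_k$, and $\mathcal G_{-ut}$ for $\mathcal G_{-\lfloor ut\rfloor}$. For a discrete process $P_k=P_0\circ T^k$ with $H(P_0)<\infty$, put
$$\mathcal G^P_k=\mathcal G_k\vee P_{\ge k},\qquad h(P\mid\mathcal G)=H(P_0\mid\mathcal G_{-\infty}\vee P_{<0}).$$
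The latter is the entropy of $P$ relative to $\mathcal G_{-\infty}$.

**Lemma 2.2.** $h(P\mid\mathcal G)=H(P_{-1}\mid\mathcal G_{-1}\vee P_{\ge0})-I(\mathcal G_{-1};P_{\ge0}\mid\mathcal G_0)$. *In particular, the last mutual information is at most $H(P_0)$.*

*Proof.* Consider $H(P_{[-1,n)}\mid\mathcal G_{-1})-H(P_{[0,n)}\mid\mathcal G_0)$. By stationarity it equals $H(P_0\mid\mathcal G_{-n}\vee P_{[-n,0)})$. By the chain rule it equals $H(P_{-1}\mid\mathcal G_{-1}\vee P_{[0,n)})-I(\mathcal G_{-1};P_{[0,n)}\mid\mathcal G_0)$. Let $n\to\infty$. ∎

**The grid.** Translate the dyadic grid by a uniform vector in $[0,1]^N$. The probability that $x_0$ is within $2^{-n}n^{-2}$ of the boundary of its cube of side $2^{-n}$ is at most $2Nn^{-2}$. By Fubini, we may fix a translate for which these probabilities are summable. By stationarity and Borel–Cantelli, for all $\alpha,\epsilon>0$, almost surely
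$$B(x_j,e^{-(\alpha+\epsilon)j})\subset Q_{\alpha j}(x_j)\quad\text{for all large }j.\tag{2.1}$$
The same holds with $x_{-j}$ or $x_0$ in place of $x_j$.

Put $Y_t=Q_t(x_0)$. It follows that $\underline{\dim}(\mathcal F)$ and $\overline{\dim}(\mathcal F)$ are the lower and upper limits of $J(Y_t\mid\mathcal F)/t$. Since $Y_t$ takes $O(e^{dt})$ values, we always have $J(Y_t\mid\mathcal F)\lesssim dt$.

## 3. Pairs of nearby orbits

Fix $\eta>0$ smaller than $|\lambda|$ for every nonzero exponent $\lambda$. The parameter $\epsilon>0$ will always satisfy $5\epsilon<\eta$ and $\eta+4\epsilon<|\lambda|$ for these $\lambda$.

Let $T_{x_k}M=\bigoplus E_\lambda$ be the Oseledets splitting. Write $v^\lambda$ for the components of a vector $v$, and $v^s,v^c,v^u$ for their sums over negative, zero and positive exponents. There are measurable Lyapunov norms $\|v\|=\max_\lambda\|v^\lambda\|$ and a tempered $\ell$ such that [A, §4.3]
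$$|v|\le\|v\|\le\ell(T^k\omega)|v|,\qquad e^{\lambda-\epsilon}\|v^\lambda\|\le\|A_kv^\lambda\|\le e^{\lambda+\epsilon}\|v^\lambda\|.$$

Choose $\epsilon'>0$ with $e^{\lambda-\epsilon}-2\epsilon'\ge e^{\lambda-2\epsilon}$ and $e^{\lambda+\epsilon}+\epsilon'\le e^{\lambda+2\epsilon}$ whenever $\lambda$ or $-\lambda$ is an exponent. In the Lyapunov norms, the maps $A_k^{\pm1}$ are uniformly bounded. So (H2) gives a tempered $r\le1$, below the injectivity radius, with the following property. Put $r_k=r\circ T^k$. If $\|v\|\le r_k$, then $\tilde v=\exp_{x_{k+1}}^{-1}f_k(\exp_{x_k}v)$ is defined, and
$$\|\tilde v-A_kv\|\le\epsilon'(\|v\|/r_k)^\beta\|v\|,\qquad\|v-A_k^{-1}\tilde v\|\le\epsilon'(\|v\|/r_k)^\beta\|\tilde v\|.\tag{3.1}$$

In what follows, $\omega$ is a typical point and $\omega'\in\Omega$ is arbitrary. Primes mark the coordinates of $\omega'$. We say that $\omega'$ *shadows* $\omega$ on $[p,p']$ if

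* $x'_k=\exp_{x_k}v_k$ with $\|v_k\|\le r_k$ for $p\le k\le p'$, and
* $f'_k=f_k$ for $p\le k<p'$.

The norms and radii here are those of $\omega$.

**Lemma 3.1.** *Let $\sigma\le\tau$, and suppose that $(\sigma-2\epsilon,\tau+2\epsilon)$ contains no exponent. Write $v=v^-+v^+$ for the parts with exponents below and above this interval. Suppose that $\omega'$ shadows $\omega$ on $[p,p']$, and let $p\le k\le p'$.*

*(i) If $\|v_k^+\|\ge\frac12\|v_k\|$, then $\|v_k\|\le2e^{-\tau(p'-k)}\|v_{p'}\|$.*

*(ii) If $\|v_k^-\|\ge\frac12\|v_k\|$, then $\|v_k\|\le2e^{\sigma(k-p)}\|v_p\|$.*

At least one of the two cases always applies.

*Proof.* In case (i), the first error in (3.1) is at most $\epsilon'\|v_k\|\le2\epsilon'\|v_k^+\|$. By the choice of $\epsilon'$,
$$\|v_{k+1}^+\|\ge e^\tau\|v_k^+\|,\qquad\|v_{k+1}^-\|\le e^\sigma\|v_k\|\le2\|v_{k+1}^+\|.$$
So the hypothesis of (i) holds at time $k+1$, and we iterate. Case (ii) is the same argument backwards, using the second inequality in (3.1). ∎

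Call a filtration $\mathcal G$ *$\epsilon$-adapted* if there are a $\mathcal G_0$-measurable variable $\xi$, with values in a standard Borel space, and a measurable integer $p(\omega)\ge0$ with the following property. For almost every $\omega$, every $\omega'$ with $\xi(\omega')=\xi(\omega)$ satisfies $f'_k=f_k$ for all $k\ge0$ and shadows $\omega$ on $[p(\omega),\infty)$. Any larger filtration is then also $\epsilon$-adapted.

Put $\mathcal S_0=\mathcal S^\eta$ and $\mathcal U_0=\mathcal U^\eta$. Since the cubes are nested, $\mathcal S_k=T^{-k}\mathcal S_0$ is a filtration. Since $\ell$ and $r$ are tempered, $\mathcal S$ is $\epsilon$-adapted for every $\epsilon$.

**Lemma 3.2.** *There are a set $\Lambda$ of positive probability and a discrete variable $P_0$ of finite entropy, determining $q_0$, with the following property. If $T^p\omega\in\Lambda$ and $(a'_k,P'_k)=(a_k,P_k)$ for $p\le k<p'$, where $p<p'$, then $\omega'$ shadows $\omega$ on $[p,p']$. In particular, $\mathcal A^P$ is $\epsilon$-adapted.*

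*Proof.* For large $c$, the set $\Lambda=\{\ell\le c,\ r_k\ge e^{-k}/c\text{ for all }k\ge0\}$ has positive probability. Let $R$ be the return time to $\Lambda$, and let $b$ be a large constant. Put $P_0=(q_0,R,Q_{bR}(x_0))$ on $\Lambda$, and $P_0=q_0$ elsewhere.

By Kac's lemma, $R$ is integrable on $\Lambda$, so it has finite entropy there. Given $R$, the cube takes $O(e^{dbR})$ values. Hence $H(P_0)<\infty$.

Let $\omega\in\Lambda$ and $P'_0=P_0$. Then $\|v_0\|=O(e^{-bR})$, uniformly in $\omega$. While $\|v_k\|\le r_k$ and $f'_k=f_k$, each step multiplies $\|v_k\|$ by at most a fixed constant. If $b$ is large, induction gives $\|v_k\|\le e^{-R}/c\le r_k$ for $k\le R$, as long as the maps agree. Apply this at successive visits to $\Lambda$. ∎

**Time reversal.** The estimates (2.1), (3.1) and Lemma 3.1 hold in both directions of time. So the arguments of §4 also apply with $T$, $x_k$, $\lambda$, $\mathcal S_0$ replaced by $T^{-1}$, $x_{-k}$, $-\lambda$, $\mathcal U_0$. Adaptedness then means that $f'_k=f_k$ for $k<0$ and that $\omega'$ shadows $\omega$ on $(-\infty,-p]$. The one step that is not symmetric is noted in the proof of Lemma 4.1(e).

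## 4. Tails and partial dimensions

Let $\mathcal G$ be an $\epsilon$-adapted filtration. For $\alpha>0$, define
$$X_l^\alpha=Q_{\alpha l}(x_l),\qquad\mathcal H_0^\alpha=\bigcap_{L}\Big(\mathcal G_0\vee\sigma(X_l^\alpha:l\ge L)\Big),\qquad\mathcal H_k^\alpha=T^{-k}\mathcal H_0^\alpha .$$
We call $\mathcal H^\alpha$ the *tail* of $\mathcal G$ at rate $\alpha$. It increases with $\alpha$.

An interval $\Delta=(\alpha_-,\alpha_+)\subset(0,\infty)$ is *clear* if $|\alpha+\lambda|>3\epsilon$ for every $\alpha\in\Delta$ and every exponent $\lambda$.

**Lemma 4.1.** *Let $\Delta$ be clear and let $\alpha\in\Delta$.*

*(a) The tail $\mathcal H=\mathcal H^\alpha$ does not depend on $\alpha\in\Delta$. For every finite-valued $\mathcal H_0$-measurable $Z$ and every $\delta>0$, there are $(\mathcal G_0\vee X_l^\alpha)$-measurable $Z_l$, with values in the range of $Z$, such that $\mathbb P(Z_l\ne Z\text{ infinitely often})<\delta$.*

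*(b) There are $\mathcal H_0$-measurable $\hat X_j^\alpha$ such that almost surely $\hat X_j^\alpha=X_j^\alpha$ for all large $j$. Hence $\sigma(X_j^\alpha:j\ge0)\subset\mathcal H_0\vee C$ for some discrete $C$.*

*(c) $\mathcal H_{-1}=\mathcal G_{-1}\vee\mathcal H_0$. In particular, $\mathcal H$ is a filtration.*

*(d) If $u>1/\alpha_+$, then $J(Y_t\mid\mathcal H_{-ut})\approx0$.*

*(e) If $\alpha_+=\infty$, then $J(Y_t\mid\mathcal H_0)\approx0$. If in addition all the maps are injective, then $\mathcal H_0=\mathcal G_0\vee x_0$.*

*Proof.* Let $\alpha'\in\Delta$. Let $X_{j,l}$ be a most likely value of $X_j^{\alpha'}$ given $(\xi,X_l^\alpha)$. We claim that almost surely there is $j_0$ such that
$$\text{for every }j\ge j_0,\qquad X_{j,l}=X_j^{\alpha'}\ \text{ for all large }l.\tag{4.1}$$

Suppose that $\omega'$ has the same $(\xi,X_l^\alpha)$ as $\omega$. Then $\|v_l\|=O(\ell(T^l\omega)e^{-\alpha l})$. Apply Lemma 3.1 on $[p,l]$ with
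$$\sigma=-\max(\alpha,\alpha')-\epsilon,\qquad\tau=-\min(\alpha,\alpha')+\epsilon.$$
For fixed $j\ge p$, the bound in case (i) tends to zero as $l\to\infty$, uniformly in $\omega'$. So for large $l$, both cases give $\|v_j\|\le2e^{-(\alpha'+\epsilon)(j-p)}$.

By (2.1) with $\epsilon/2$, this forces $x'_j\in Q_{\alpha'j}(x_j)$ once $j\ge j_0(\omega)$. Thus $X_j^{\alpha'}$ is constant on the atom of $(\xi,X_l^\alpha)$ through $\omega$. This proves (4.1).

(a) Let $Z$ be $\mathcal H_0^{\alpha'}$-measurable, with finitely many integer values. Choose $L$ with $\mathbb P(j_0>L)<\delta/2$. Outside a set of probability less than $\delta/2$, $Z$ equals a function of $\mathcal G_0$ and finitely many $X_j^{\alpha'}$ with $j\ge L$. Substitute $X_{j,l}$ for $X_j^{\alpha'}$ in this function to define $Z_l$.

By (4.1), $Z_l$ has the required property. The variable $\limsup Z_l$ is $\mathcal H_0^\alpha$-measurable, and $\delta$ is arbitrary. So $\mathcal H_0^{\alpha'}\subset\mathcal H_0^\alpha$, and equality follows by symmetry.

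(b) Take $\alpha'=\alpha$. Let $\hat X_j^\alpha$ be the eventual value of $X_{j,l}$ as $l\to\infty$, or a fixed cube of the same size if there is none. Let $C$ be the finite list of pairs $(j,X_j^\alpha)$ with $\hat X_j^\alpha\ne X_j^\alpha$.

(c) We have $\mathcal H_{-1}=\bigcap_L\big(\mathcal G_{-1}\vee\sigma(Q_{\alpha(j+1)}(x_j):j\ge L)\big)$, which contains $\mathcal G_{-1}\vee\mathcal H_0$.

Conversely, take $\alpha'>\alpha$ in $\Delta$. For every large $L$, an event in $\mathcal H_{-1}$ is a function of $\mathcal G_{-1}$ and $(X_j^{\alpha'})_{j\ge L}$. Substituting $\hat X_j^{\alpha'}$ gives an event in $\mathcal G_{-1}\vee\mathcal H_0$. The probability that the two events differ tends to zero as $L\to\infty$.

(d) Choose $\alpha\in\Delta$ with $1/\alpha<u$. For some $L$, the event $B=\{\hat X_j^\alpha=X_j^\alpha\text{ for all }j\ge L\}$ has positive probability. By Birkhoff's theorem, for all large $t$ there is $l\in[t/\alpha,ut]$ with $T^{-l}\omega\in B$. For this $l$,
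$$\hat X_l^\alpha\circ T^{-l}=Q_{\alpha l}(x_0)\subset Y_t.$$
So $Y_t$ eventually belongs to an $\mathcal H_{-ut}$-measurable list of at most $ut+1$ cubes. Apply Lemma 2.1(a) with uniform weights on this list.

(e) Here every exponent exceeds $-\alpha+3\epsilon$, so case (i) of Lemma 3.1 always applies with $\sigma=\tau=-\alpha+\epsilon$. If $\omega'$ has the same $\xi$ as $\omega$, and the same $X_l^\alpha$ for all large $l$, it follows that $x'_p=x_p$.

For injective maps this gives $x'_0=x_0$, so $x_0$ is $\mathcal H_0$-measurable. The inclusion $\mathcal H_0\subset\mathcal G_0\vee x_0$ holds because $\xi$ and $x_0$ determine all $X_l^\alpha$.

In general, $x_0$ is an isolated point of $(f_{p-1}\circ\dots\circ f_0)^{-1}(x_p)$, because the derivative at $x_0$ is invertible. So $x_0$ is determined by $\xi$, by $(X_j^\alpha)_{j\ge0}$, and by one discrete variable, namely a sufficiently small cube containing it. In reversed time the cube is not needed, since $x_{-p}$ and the maps determine $x_0$. Now use (b) and Lemma 2.1(d). ∎

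The next proposition is the main step.

**Proposition 4.2.** *Let $\Delta$ be clear, let $\mathcal H$ be the corresponding tail, and put $\kappa=I(\mathcal G_{-1};\mathcal H_0\mid\mathcal G_0)$. Then $\kappa\le d\alpha_-$. For $1/\alpha_+<u<u'<1/\alpha_-$,*
$$J(Y_t\mid\mathcal G_{-ut})-J(Y_t\mid\mathcal G_{-u't})\approx(u'-u)\,t\,\kappa.\tag{4.2}$$
*If $\alpha_+=\infty$, then the inequality $\lesssim$ in (4.2) holds for all $0\le u<u'$.*

*Proof. Lower bound.* Let $\alpha\in\Delta$ and $0\le u<u'\le1/\alpha$. Let $Z$ be finite-valued and $\mathcal H_0$-measurable, and take $Z_l$ from Lemma 4.1(a). For $0<\theta<1$, put
$$\rho(z)=\frac{\mathbb P(Z=z\mid\mathcal G_{-1})}{\mathbb P(Z=z\mid\mathcal G_0)},\qquad\rho_\theta(z)=\theta+(1-\theta)\min\{\rho(z),1/\theta\},$$
with $0/0=1$. Then $\theta\le\rho_\theta(z)\le1/\theta$ and $\mathbb E[\rho_\theta(z)\mid\mathcal G_0]\le1$. Also
$$\liminf_{\theta\to0}\mathbb E\log\rho_\theta(Z)\ge\mathbb E\log\rho(Z)=I(\mathcal G_{-1};Z\mid\mathcal G_0).$$

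For $l\le u't$, the cube $X_l^\alpha\circ T^{-l}=Q_{\alpha l}(x_0)$ is a function of $Y_t$. Hence $Z_l\circ T^{-l}=z_l(Y_t)$, where $z_l(y)$ is $\mathcal G_{-l}$-measurable for each cube $y$. Define
$$w(y)=\mathbb P(Y_t=y\mid\mathcal G_{-ut})\prod_{l=\lfloor ut\rfloor}^{\lfloor u't\rfloor-1}\big(\rho_\theta(z)\circ T^{-l}\big)\Big|_{z=z_l(y)} .$$
The $l$-th factor is $\mathcal G_{-l-1}$-measurable, and its conditional expectation given $\mathcal G_{-l}$ is at most one. So $w(y)$ is $\mathcal G_{-u't}$-measurable and $\mathbb E\sum_yw(y)\le1$. Lemma 2.1(a) gives
$$J(Y_t\mid\mathcal G_{-ut})-J(Y_t\mid\mathcal G_{-u't})\gtrsim\sum_{l=\lfloor ut\rfloor}^{\lfloor u't\rfloor-1}\log\rho_\theta(Z_l)\circ T^{-l}.$$

Choose $L$ so that $B=\{Z_l\ne Z\text{ for some }l\ge L\}$ has probability less than $\delta$. For $l\ge L$,
$$\log\rho_\theta(Z_l)\ge\log\rho_\theta(Z)-2|\log\theta|\,1_B.$$
By Birkhoff's theorem, the sum is $\gtrsim(u'-u)t\,\big(\mathbb E\log\rho_\theta(Z)-2\delta|\log\theta|\big)$. Let $\delta\to0$, then $\theta\to0$, and then let $Z$ increase to $\mathcal H_0$. This proves the lower bound in (4.2).

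Take $u=0$ and $u'=1/\alpha$. Since $J(Y_t\mid\mathcal G_0)\lesssim dt$, we also get $\kappa\le d\alpha$ for every $\alpha\in\Delta$.

*Upper bound.* By Lemma 4.1(c), $\mathcal H_{-n}\vee\mathcal G_{-l}=\mathcal H_{-l}$ for $l\ge n$. Since $\kappa<\infty$, the chain rule gives
$$\iota(\mathcal G_{-n'};\mathcal H_{-n}\mid\mathcal G_{-n})=\sum_{l=n}^{n'-1}\iota(\mathcal G_{-1};\mathcal H_0\mid\mathcal G_0)\circ T^{-l}.\tag{4.3}$$
The left side of (4.2) equals $\iota(Y_t;\mathcal G_{-u't}\mid\mathcal G_{-ut})$. By Lemma 2.1(f) with $\mathcal Z=\mathcal H_{-ut}$, by (4.3) and by Birkhoff's theorem, it is
$$\lesssim(u'-u)t\kappa+J(Y_t\mid\mathcal H_{-ut}).$$
The last term is $\approx0$ by Lemma 4.1(d) or (e). ∎

### Proof of Theorem B(a)

By time reversal, it suffices to treat the negative exponents $-\chi_1<\dots<-\chi_s$. Put $\chi_0=\infty$ and $\chi_{s+1}=0$.

Since $\mathcal S$ is $\epsilon$-adapted for every $\epsilon$, its tail is the same for all rates in $(\chi_{i+1},\chi_i)$. Call this tail $\mathcal H^{(i)}$. Then $\mathcal H^{(0)}\supset\dots\supset\mathcal H^{(s)}=\mathcal S$. Define
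$$\kappa_i=I(\mathcal S_{-1};\mathcal H^{(i)}_0\mid\mathcal S_0)<\infty,\qquad\gamma_i=\gamma_{-\chi_i}=\frac{\kappa_{i-1}-\kappa_i}{\chi_i}\ge0 .$$
We claim that for every $i$ and every $u\ge0$,
$$J(Y_t\mid\mathcal H^{(i)}_{-ut})\approx t\sum_{j=1}^{i}\gamma_j\,(1-u\chi_j)^+.\tag{4.4}$$

Apply Proposition 4.2 to $\mathcal G=\mathcal H^{(i)}$. For $j\le i$, the tail of $\mathcal G$ at rates in $(\chi_{j+1},\chi_j)$ is $\mathcal H^{(j)}$, because $\mathcal S\subset\mathcal G\subset\mathcal H^{(j)}$. By Lemma 4.1(c) and the chain rule, the corresponding constant is
$$I(\mathcal S_{-1};\mathcal H_0^{(j)}\mid\mathcal H_0^{(i)})=\kappa_j-\kappa_i=\sum_{j<k\le i}\gamma_k\chi_k .$$
So for $j<i$, the two sides of (4.4) have the same increments, up to $o(t)$, over compact subintervals of $(1/\chi_j,1/\chi_{j+1})$.

Over any interval of length $\delta$, the increment of the left side is $O(\delta t)+o(t)$. This follows from Lemma 2.1(b) and the last assertion of Proposition 4.2. Finally, both sides are $\approx0$ for $u>1/\chi_i$, by Lemma 4.1(d). Adding the increments and letting $\delta\to0$ proves (4.4).

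For $\alpha\in(\chi_{i+1},\chi_i)$ with $\alpha\ge\eta$, Lemma 4.1(b) gives a discrete $C$ with
$$\mathcal H_0^{(i)}\subset\mathcal S^\alpha\subset\mathcal H_0^{(i)}\vee C.\tag{4.5}$$
By Lemma 2.1(b),(d) and (4.4) with $u=0$, we get $\dim(\mathcal S^\alpha)=\gamma_1+\dots+\gamma_i$. In particular, the $\gamma_i$ do not depend on $\eta$. Since $\eta$ may be taken arbitrarily small, the formula holds for all $\alpha$ in the gap.

It remains to prove that $\gamma_i\le m$, where $\chi=\chi_i$ and $m=m_{-\chi}$. Choose $c>0$ such that no other exponent is within $3c$ of $-\chi$, and $(1+\beta)(\chi-c)>\chi+2c$. Take $\epsilon\le c$ and $\max(\eta,\chi-c)<\alpha<\chi$.

Let $\omega'$ lie in the $\mathcal S^\alpha$-atom of $\omega$. In this paragraph $j$ is large, and implied constants depend on $\omega$ but not on $\omega'$. We have $|v_j|=O(e^{-\alpha j})$. By (3.1) and temperedness, the errors $e_j=v_{j+1}-A_jv_j$ satisfy $\|e_j\|=O(e^{-(\chi+2c)j})$.

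* For $\lambda<-\chi$, we have $\|v_{j+1}^\lambda\|\le e^{-(\chi+2c)}\|v_j^\lambda\|+\|e_j\|$. Iterate this forwards.
* For $\lambda>-\chi$, we have $\|v_j^\lambda\|\le e^{\chi-2c}(\|v_{j+1}^\lambda\|+\|e_j\|)$. Iterate this to infinity, using $e^{(\chi-2c)l}\|v_l\|\to0$.

In both cases $\|v_j^\lambda\|=O(e^{-(\chi+c)j})$.

Put $u=1/(\chi+c)$ and $j=\lfloor ut\rfloor$. Then $v_j$ lies within $O(e^{-t})$ of a ball of radius $O(e^{-\alpha j})$ in the $m$-dimensional space $E_{-\chi}$. So $Q_t(x_j)$ takes $O(e^{m(1-u\alpha)t})$ values on the atom. By (4.5) and Lemma 2.1(b)–(d),
$$J(Q_t(x_j)\mid\mathcal H_0^{(i)})\lesssim m(1-u\alpha)t.$$
The left side has the same law as $J(Y_t\mid\mathcal H^{(i)}_{-ut})$, which is $\approx\gamma_i(1-u\chi)t$ by (4.4). Letting $\alpha\uparrow\chi$ gives $\gamma_i\le m$. ∎

## 5. The lower bound in Theorem B(b)

**Transverse cones.** Fix $\epsilon$. The closed cones
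$$K^s=\{v:\|v-v^s\|\le\tfrac12\|v\|\},\qquad K^u=\{v:\|v-v^u\|\le\tfrac12\|v\|\}$$
in $T_{x_0}M$ meet only at $0$. Choose closed cones $\hat K^s,\hat K^u\subset\mathbb R^N$ that meet only at $0$ and whose interiors contain $K^s\setminus\{0\}$ and $K^u\setminus\{0\}$. By compactness of the unit sphere, they can be chosen measurably from a fixed countable family.

Let $C$ be the discrete variable that records these two cones, an integer $n=n(\omega)$, and the cubes $Q_n(x_k)$ for $|k|\le n$.

If $n(\omega)$ is large enough, every $\omega'$ in the $(\mathcal S_0\vee C)$-atom of $\omega$ shadows $\omega$ on all of $[0,\infty)$. Moreover $\|v_l\|\le e^{-\eta l+o(l)}$. Lemma 3.1(i), with $\sigma=\tau=-\eta/2$ and $p'\to\infty$, shows that $v_0\in K^s$. Since $x'_0-x_0=v_0+O(|v_0|^2)$, a further increase of $n$ ensures that $x'_0-x_0\in\hat K^s$. In the same way, we arrange that $x'_0-x_0\in\hat K^u$ on the $(\mathcal U_0\vee C)$-atom of $\omega$.

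Let $\mathcal L^s$ and $\mathcal L^u$ be the sets of values of $Y_t$ that have positive conditional probability given $\mathcal S_0\vee C$ and $\mathcal U_0\vee C$, respectively. Each cube in such a set contains the $x_0$-coordinate of a typical point of the corresponding atom.

Let $\omega_1,\omega_2$ be typical points with the same $C$. If two cubes lie in $\mathcal L^s(\omega_1)\cap\mathcal L^u(\omega_2)$, the difference of their centres is within $\sqrt N e^{-t}$ of both $\hat K^s$ and $\hat K^u$. This difference is therefore $O(e^{-t})$, with a constant depending only on $C$. Hence
$$\#\big(\mathcal L^s(\omega_1)\cap\mathcal L^u(\omega_2)\big)\le\Gamma(C)\tag{5.1}$$
for some $\Gamma(C)\in[1,\infty)$ independent of $t$.

**Two systems of weights.** Put $\mathcal F=\mathcal A_0\vee C$, which is contained in both $\mathcal S_0\vee C$ and $\mathcal U_0\vee C$. Put $\pi(y)=\mathbb P(y\in\mathcal L^s\mid\mathcal F)$, and define
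$$w^s(y)=1_{\mathcal L^s}(y)\,\frac{\mathbb P(Y_t=y\mid\mathcal F)}{\pi(y)},\qquad w^u(y)=1_{\mathcal L^u}(y)\,\frac{\pi(y)}{\Gamma(C)},$$
with $w^s(y)=0$ when $\pi(y)=0$.

Conditioning on $\mathcal F$ gives $\mathbb E\sum_yw^s(y)\le1$. Integrating (5.1) in $\omega_1$, with respect to the conditional law given $\mathcal F$ at $\omega_2$, gives $\sum_yw^u(y)\le1$. Almost surely $Y_t\in\mathcal L^s\cap\mathcal L^u$ and $\pi(Y_t)>0$. So Lemma 2.1(a) gives
$$J(Y_t\mid\mathcal S_0\vee C)+J(Y_t\mid\mathcal U_0\vee C)\lesssim-\log\big(w^s(Y_t)w^u(Y_t)\big)=J(Y_t\mid\mathcal F)+\log\Gamma(C).$$
By Lemma 2.1(d) and Theorem B(a), we conclude that $(\delta^s+\delta^u)t\lesssim J(Y_t\mid\mathcal A_0)$. ∎

## 6. The upper bound in Theorem B(b)

Fix $\epsilon$ and take $P$ from Lemma 3.2. Put $g_k=(a_k,P_k)$ and
$$\mathcal G_k=\sigma(g_j:j\ge k),\qquad\check{\mathcal G}_k=\mathcal A_{-\infty}\vee P_{<-k}.$$
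By Lemma 3.2, $\mathcal G$ is $\epsilon$-adapted, and $\check{\mathcal G}$ is $\epsilon$-adapted in reversed time. The interval $\Delta=(3\epsilon,\eta+\epsilon)$ is clear in both directions of time.

Let $\mathcal H,\check{\mathcal H}$ be the corresponding tails. Their constants in Proposition 4.2 satisfy $\kappa,\check\kappa\le3d\epsilon$. Since $\eta\in\Delta$, Lemma 4.1(b) gives $\mathcal S_0\subset\mathcal H_0\vee C$ and $\mathcal U_0\subset\check{\mathcal H}_0\vee C$ for a discrete $C$. Therefore
$$J(Y_t\mid\mathcal H_0)\lesssim\delta^st,\qquad J(Y_t\mid\check{\mathcal H}_0)\lesssim\delta^ut.\tag{6.1}$$
Put $n=\lceil2t/\eta\rceil$ and $W=P_{[0,n)}$. We prove three estimates.

**Step 1.** $J(Y_t\mid g_{[-n,n)})\lesssim m_0t$.

By Birkhoff's theorem, for $t\ge t_0(\omega)$ there is $p\in[-n,-n/2]$ with $T^p\omega\in\Lambda$. Every $\omega'$ with the same $g_{[-n,n)}$ then shadows $\omega$ on $[p,n]$.

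If $\|v_0\|=\|v_0^u\|$, apply Lemma 3.1(i) with $\sigma=\tau=\eta$. If $\|v_0\|=\|v_0^s\|$, apply Lemma 3.1(ii) with $\sigma=\tau=-\eta$. In both cases $\|v_0\|\le2e^{-t}$. In the remaining case, $v_0$ lies in the cone $K^c=\{v:\|v^c\|=\|v\|\}$.

Choose a rational linear map $\Pi:\mathbb R^N\to\mathbb R^{m_0}$ with $|\Pi v|\ge2|v|$ on $K^c$, by approximating a large multiple of the central projection. Choose a dyadic cube $Q\ni x_0$ so small that $|\Pi(x'_0-x_0)|\ge|x'_0-x_0|$ whenever $x'_0\in Q$ and $v_0\in K^c$. Make these choices measurably, and let $C'=(t_0,\Pi,Q)$.

For $t\ge t_0$, any two typical points in an atom of $g_{[-n,n)}\vee C'$ satisfy
$$|x'_0-x_0|\le\max\{2e^{-t},\,|\Pi(x'_0-x_0)|\}.$$
Divide $\Pi(M)$ into $O(e^{m_0t})$ pieces of diameter at most $e^{-t}$. The typical points of the atom that lie over one piece have their $x_0$-coordinates in $O(1)$ cubes. Lemma 2.1(c),(d) completes the step.

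**Step 2.** $\iota(g_{[-n,0)};\mathcal H_0\mid\mathcal A_0\vee W)\lesssim n\kappa$.

Fix $L$. Put $\mathcal E=\mathcal A_0\vee P_{[0,L)}$ and $\psi=\iota(g_{-1};\mathcal H_0\mid\mathcal E)$. By the chain rule,
$$I(g_{-1};\mathcal H_0\mid\mathcal E)=\kappa+I(g_{-1};P_{\ge0}\mid\mathcal A_0)-I(g_{-1};P_{[0,L)}\mid\mathcal A_0).$$
Lemma 2.2 gives $I(g_{-1};P_{\ge0}\mid\mathcal A_0)\le2H(P_0)<\infty$. So $\psi$ exists and is integrable, and $\mathbb E\psi\to\kappa$ as $L\to\infty$.

Let $n\ge L$, and put $\mathcal F_l=\mathcal A_{-l}\vee P_{[-l,n)}$. Then $T^l\mathcal E\subset\mathcal F_l$, and $\mathcal F_l\vee\mathcal H_0=\mathcal H_{-l}$ by Lemma 4.1(c). Hence
$$\psi\circ T^{-l}=\iota(g_{-l-1};\mathcal F_l\mid T^l\mathcal E)+\iota(g_{-l-1};\mathcal H_0\mid\mathcal F_l).$$
Sum over $0\le l<n$, and note that $\mathcal F_{l+1}=\mathcal F_l\vee g_{-l-1}$. The first terms on the right have sum $\gtrsim0$ by Lemma 2.1(e). By the chain rule, the second terms add up to the quantity we are estimating. That quantity is therefore $\lesssim n\,\mathbb E\psi$. Let $L\to\infty$.

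**Step 3.** $\iota(\check{\mathcal H}_0;W\mid\mathcal A_0)\lesssim n\check\kappa$.

The left side equals
$$J(W\mid\mathcal A_0)-J(W\mid\check{\mathcal G}_0)+\iota(\check{\mathcal H}_0;W\mid\check{\mathcal G}_0).$$
Since $\check{\mathcal G}_0\vee W=\check{\mathcal G}_{-n}$, the last term is $\approx n\check\kappa$ by (4.3) in reversed time. The quantity $J(W\mid\check{\mathcal G}_0)$ is a Birkhoff sum, so it is $\approx n\,h(P\mid\mathcal A)$. For fixed $L$, Lemma 2.1(e) gives
$$J(W\mid\mathcal A_0)=\sum_{0\le k<n}J(P_k\mid\mathcal A_0\vee P_{[0,k)})\lesssim\sum_{L\le k<n}J(P_k\mid\mathcal A_{k-L}\vee P_{[k-L,k)}).$$
The right side is $\approx n\,H(P_0\mid\mathcal A_{-L}\vee P_{[-L,0)})$. This conditional entropy tends to $h(P\mid\mathcal A)$ as $L\to\infty$, which completes the step.

**Conclusion.** Since $\mathcal A_0\vee W\subset\mathcal H_0$,
$$J(Y_t\mid\mathcal A_0)=J(Y_t\mid\mathcal H_0)+\iota(Y_t;\mathcal H_0\mid\mathcal A_0\vee W)+\iota(Y_t;W\mid\mathcal A_0).$$

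* The first term is $\lesssim\delta^st$ by (6.1).
* The second is $\lesssim n\kappa+m_0t$, by Lemma 2.1(f) with $\mathcal Z=g_{[-n,0)}$, Lemma 2.1(b), and Steps 1 and 2.
* The third is $\lesssim n\check\kappa+\delta^ut$, by Lemma 2.1(f) with $\mathcal Z=\check{\mathcal H}_0$, Step 3, and (6.1).

Hence $\overline{\dim}(\mathcal A_0)\le\delta^s+\delta^u+m_0+12d\epsilon/\eta$. Let $\epsilon\to0$. ∎

## 7. Proof of Theorem B(c)

For a filtration $\mathcal G\supset\mathcal A$, put $\phi(\mathcal G)=I(\mathcal G_{-1};x_0\mid\mathcal G_0)$. Then $\phi(\mathcal A)=h^F$. By Lemma 4.1(e), and since $\kappa_s=0$,
$$\phi(\mathcal S)=\kappa_0=\sum_{\lambda<0}\gamma_\lambda|\lambda|.$$

We first show that, for every discrete process $P$ with $H(P_0)<\infty$,
$$\phi(\mathcal G^P)=\phi(\mathcal G)+h(P\mid\mathcal G).\tag{7.1}$$
Consider the filtration $\mathcal B_k=\mathcal G_k\vee x_k$. By injectivity, $\mathcal B_{-1}=\mathcal G_{-1}\vee x_0$. Also $\mathcal B_{-\infty}$ is the full σ-algebra, so $h(P\mid\mathcal B)=0$. The chain rule gives
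$$\phi(\mathcal G^P)=I(\mathcal G_{-1};x_0\mid\mathcal G_0\vee P_{\ge0})+H(P_{-1}\mid\mathcal G_{-1}\vee P_{\ge0})-H(P_{-1}\mid\mathcal B_{-1}\vee P_{\ge0}),$$
$$I(\mathcal G_{-1};x_0\mid\mathcal G_0\vee P_{\ge0})=\phi(\mathcal G)+I(\mathcal B_{-1};P_{\ge0}\mid\mathcal B_0)-I(\mathcal G_{-1};P_{\ge0}\mid\mathcal G_0).$$
All the subtracted terms are finite. Substitute the second identity into the first, and apply Lemma 2.2 to $\mathcal G$ and to $\mathcal B$. This proves (7.1).

Now let $P$ be any finite-entropy refinement of the process in Lemma 3.2. Let $\mathcal G=\mathcal A^P$, and let $\mathcal H$ and $\kappa\le3d\epsilon$ be as in §6. We have $\mathcal G_0\subset\mathcal H_0\subset\mathcal G_0\vee x_0$. By (7.1), the chain rule and Lemma 4.1(c),
$$h^F+h(P\mid\mathcal A)=\phi(\mathcal G)=\kappa+\phi(\mathcal H).\tag{7.2}$$

By Lemma 4.1(b), $\mathcal H_0\subset\mathcal S_0^P\subset\mathcal H_0\vee C$ for a discrete $C$. So for every $u\ge0$,
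$$0\lesssim J(Y_t\mid\mathcal H_{-ut})-J(Y_t\mid\mathcal S^P_{-ut})\lesssim J(C\mid\mathcal H_0)\circ T^{-\lfloor ut\rfloor}.$$
The right side is $o(t)$ in probability.

Both $\mathcal H$ and $\mathcal S^P$ are $\epsilon$-adapted. Apply (4.2) to each of them, with an unbounded clear interval. By Lemma 4.1(e), the two constants are $\phi(\mathcal H)$ and $\phi(\mathcal S^P)$, so these are equal. Since $\mathcal S_{-\infty}$ is the full σ-algebra, (7.1) gives $\phi(\mathcal S^P)=\phi(\mathcal S)$. Thus (7.2) yields
$$0\le h^F+h(P\mid\mathcal A)-\phi(\mathcal S)\le3d\epsilon.$$
Take the supremum over $P$, and then let $\epsilon\to0$. This proves the first formula in (1.2).

For the second formula, run the same argument in reversed time, with the constant filtration $\mathcal A_{-\infty}$ in place of $\mathcal A$. Its value of $\phi$ is zero, and $T^{-1}$ has the same entropy as $T$ relative to $\mathcal A_{-\infty}$. ∎

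## 8. Proofs of Theorem A and the Corollary

**Theorem A.** Take the natural extension of the ergodic skew product with measure $\nu^{\mathbb N}\times\mu$. Put $a_k=f_k$, and let $q_k$ be constant. Then (1.1) gives (H1). It also gives (H2), with $K$ a constant multiple of $1+\|f_0\|_{C^{1+\beta}}$. This $K$ is tempered because $\log K$ is integrable.

The point $x_0$ is independent of $\mathcal A_0$, so its conditional law is $\mu$. The pair $(f_{-1},x_0)$ is also independent of $\mathcal A_0$, so
$$I(a_{-1};x_0\mid\mathcal A_0)=I(f_{-1};x_0)=\int D_{\rm KL}(f_*\mu\,\|\,\mu)\,d\nu(f).$$
Theorem A now follows from Theorem B. ∎

**Comparison with [BL].** Suppose that the maps are diffeomorphisms with $\log\|f^{\pm1}\|_{C^{1+\beta}}\in L^1(\nu)$. The stable manifold theorem ([LQ, Chapter III]; see [BL, §4] for this regularity) gives, almost surely, a neighbourhood of $x_0$ in its stable manifold on which
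$$|x_k-x'_k|\le c(\omega)e^{-\eta'k}|x_0-x'_0|\qquad(k\ge0),$$
for some $\eta'>\eta$. By (2.1), the atom of $\mathcal S^\eta$ in the one-sided skew product therefore contains a neighbourhood of $x_0$ in the stable manifold. By definition, the atom also lies in that manifold.

Take any other measurable partition with these two properties. Stable manifolds are separable. So almost every atom of either partition is, up to a conditionally null set, a countable union of atoms of their join. The conditional measures for the join are then normalized restrictions, and the Besicovitch density theorem shows that the local dimensions agree.

Hence $\delta^s$ is the dimension $\hat d^s(\mu)$ of [BL]. The same argument with $\mathcal U^\eta$, in the two-sided skew product, gives $\delta^u=\bar d^u(\mu)$.

**Corollary (i).** The $C^2$ norms of $g^{\pm1}$ on a flag manifold are bounded by a polynomial in $\|g\|$, so (1.1) holds. Let $\theta_1>\dots>\theta_n$ be the exponents of the matrix cocycle.

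Each subspace of the flag $x_0$ is a measurable invariant subbundle for this cocycle over $T$, so it is a sum of Oseledets lines. The tangent space at $x_0$ is the quotient of $\mathfrak{gl}_n$ by the stabilizer of the flag, and the derivative is induced by conjugation. The stabilizer contains every matrix that is diagonal in the Oseledets basis. So the exponents on the flag manifold are among the nonzero numbers $\theta_i-\theta_j$ with $i\ne j$. Theorem A applies. ∎

**Corollary (ii).** The stationary probability measure is unique, hence ergodic. Put $\psi=\log(1+|x_0|)$, using the Euclidean norm of $\mathbb R^d$. Then
$$|\psi\circ T-\psi|\le\log(1+\|A\|+\|A^{-1}\|)+\log(1+|b|)\in L^1.$$
By Birkhoff's theorem, $\psi\circ T^k/k$ converges almost surely as $k\to\pm\infty$. It tends to zero in probability, so $1+|x_0|$ is tempered.

Transfer the system to the sphere by stereographic projection. This multiplies the derivative cocycle by the scalar $(1+|x_0|^2)/(1+|x_1|^2)$. So (H1) holds and the exponents are unchanged. Hypothesis (H2) holds with $K$ polynomial in $|x_0|$, $|x_1|$ and $\|A\|$. All exponents are negative, so Theorem B(b) gives exact dimensionality. ∎

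## References

[A] L. Arnold, *Random Dynamical Systems*, Springer, 1998.

[AC] P. Algoet and T. Cover, A sandwich proof of the Shannon–McMillan–Breiman theorem, *Ann. Probab.* 16 (1988).

[BL] A. Brown and H. Lee, Exact dimensionality of hyperbolic stationary measures, arXiv:2611.41830.

[BOR] S. Ben Ovadia and F. Rodriguez Hertz, Neutralized local entropy and dimension bounds for invariant measures, *Int. Math. Res. Not.* (2024).

[BPS] L. Barreira, Ya. Pesin and J. Schmeling, Dimension and product structure of hyperbolic measures, *Ann. of Math.* 149 (1999).

[BRH] A. Brown and F. Rodriguez Hertz, Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures, arXiv:2611.41798.

[F] D.-J. Feng, Dimension of invariant measures for affine iterated function systems, *Duke Math. J.* 172 (2023).

[HS] M. Hochman and B. Solomyak, On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products, *Invent. Math.* 210 (2017).

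[L] F. Ledrappier, Quelques propriétés des exposants caractéristiques, Lecture Notes in Math. 1097, Springer, 1984.

[LL] F. Ledrappier and P. Lessa, Exact dimension of Furstenberg measures, *Geom. Funct. Anal.* 33 (2023).

[LM] F. Ledrappier and M. Misiurewicz, Dimension of invariant measures for maps with exponent zero, *Ergodic Theory Dynam. Systems* 5 (1985).

[LQ] P.-D. Liu and M. Qian, *Smooth Ergodic Theory of Random Dynamical Systems*, Lecture Notes in Math. 1606, Springer, 1995.

[LS] F. Ledrappier and J.-M. Strelcyn, A proof of the estimation from below in Pesin's entropy formula, *Ergodic Theory Dynam. Systems* 2 (1982).

[LX] P.-D. Liu and J.-S. Xie, Dimension of hyperbolic measures of random diffeomorphisms, *Trans. Amer. Math. Soc.* 358 (2006).

[LY] F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms, I and II, *Ann. of Math.* 122 (1985).

[Ma] R. Mañé, A proof of Pesin's formula, *Ergodic Theory Dynam. Systems* 1 (1981).

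[Mu] S. Mukherjee, Exact dimensionality of stationary measures for random diffeomorphisms with all Lyapunov exponents equal and negative, arXiv:2609.10538.

[P] M. S. Pinsker, *Information and Information Stability of Random Variables and Processes*, Holden-Day, 1964.

[R] A. Rapaport, Exact dimensionality and Ledrappier–Young formula for the Furstenberg measure, *Trans. Amer. Math. Soc.* 374 (2021).

[S] L. Shu, Dimension theory for invariant measures of endomorphisms, *Comm. Math. Phys.* 298 (2010).

[Y] L.-S. Young, Dimension, entropy and Lyapunov exponents, *Ergodic Theory Dynam. Systems* 2 (1982).
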